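# The sharp rate in stochastic homogenization of nonconvex fully nonlinear elliptic equations in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Dirichlet problem for $F(D^2u_\varepsilon,\frac{\cdot}{\varepsilon})=f$ in a bounded convex domain of $\mathbb R^2$, where $F$ depends locally on i.i.d. random variables of arbitrary law. The operator is uniformly elliptic, three times differentiable in the Hessian and Hölder continuous in space. It need not be convex or concave, and its ellipticity ratio is arbitrary. We first show that averages of the Hessians of the correctors, and of their difference quotients, decay at the rate of the central limit theorem. We then prove that, for smooth data, the root-mean-square homogenization error in $H^1\cap L^\infty$ is $O(\varepsilon|\log\varepsilon|^{1/2})$. This bound is sharp, including the logarithm. The main tool is the Cordes $L^2$-theory of periodic problems in nondivergence-form and double-divergence-form.

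## 1. Introduction

This paper concerns the speed of homogenization for the fully nonlinear problem
$$F\left(D^2u_\varepsilon,\tfrac{\cdot}{\varepsilon}\right)=f\quad\text{in }\Omega,\qquad u_\varepsilon=g\quad\text{on }\partial\Omega.\tag{1.1}$$
Here $\Omega\subset\mathbb R^2$ is bounded and convex, and $F$ is a random uniformly elliptic operator satisfying (F1)–(F3) below.

Caffarelli, Souganidis and Wang [CSW05] proved that, in a stationary ergodic medium, $u_\varepsilon$ converges to the solution of a deterministic problem
$$\bar F(D^2u)=f\quad\text{in }\Omega,\qquad u=g\quad\text{on }\partial\Omega.\tag{1.2}$$
Caffarelli and Souganidis [CS10] obtained a subalgebraic rate under a mixing condition. For media with a finite range of dependence, Armstrong and Smart [AS14] obtained the rate $\varepsilon^\alpha$ with a small unspecified $\alpha>0$. These results hold in all dimensions and require no differentiability of $F$.

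Optimal estimates are known for linear equations and their discrete analogues [AL17, AFL22, GT23]. In the plane, they give the exponent $1$ up to logarithms. For nonlinear equations in divergence-form, optimal rates are due to Fischer and Neukamm [FN21]; see also [CG23]. Those works use energy estimates, together with a Poincaré inequality involving derivatives with respect to the medium. Problem (1.1) has no energy estimate, and discrete laws satisfy no such inequality. To our knowledge, finding the sharp rate for nonconvex $F$ has remained open.

We solve this problem in the plane for smooth operators, by proving
$$\mathbb E\left[\|u_\varepsilon-u\|_{H^1(\Omega)}^2+\|u_\varepsilon-u\|_{L^\infty(\Omega)}^2\right]\le C\varepsilon^2|\log\varepsilon|\tag{1.3}$$
together with a matching lower bound.

Our starting point is Sprekeler's work on linear periodic homogenization [Spr24]. Under the Cordes condition [Cor56], a scalar multiple of $A:D^2$ is close enough to the Laplacian for the invariant measure, and other solutions of double-divergence-form problems, to be bounded in $L^2$ without any regularity of $A$. See [ST26] for periodic Bellman and Isaacs equations in a Cordes framework. In the plane, every linearization of $F$ satisfies the Cordes condition. The influence of the medium on a corrector is governed by a double-divergence-form problem, so this theory can replace the missing energy estimate.

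One further idea is needed. Resampling one variable of the medium is a perturbation of order one, so it cannot simply be linearized. However, the Cordes estimate places the response in a weighted $L^2$-space. The quadratic Taylor remainder is then integrable with a small tail, and this tail can be absorbed in a square function estimate.

Several other ingredients are borrowed. Sensitivity estimates for correctors go back to Gloria and Otto [GO11]. Mixed-norm estimates and the accompanying duality argument come from [DO20, JO22]. Our bounds for difference quotients are closed as in [FN21]. The moment bound for the Hessian follows the large-scale regularity method of [AvL89, AL17], with the perturbed test functions of [Eva92].

We do not treat nondifferentiable operators or higher dimensions. For the $L^\infty$-norm alone, we show that the exponent $1$ is optimal, but we do not decide whether the logarithm is needed.

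The paper is organized in the following way. Section 2 contains the assumptions and the well-posedness of (1.1). In Section 3, we recall classical estimates (Section 3.1), study periodic problems (Section 3.2), and construct $\bar F$ (Section 3.3). We then state the corrector estimates (Section 3.4), and the bound (1.3) and its optimality (Section 3.5). All proofs are given in Section 4.

## 2. Framework

Let $\mathbb S$ be the space of symmetric $2\times2$ matrices, with $|M|^2=M:M$. Fix $0<\lambda\le\Lambda$ and set $\mathcal A:=\{A\in\mathbb S:\lambda I\le A\le\Lambda I\}$. A *coefficient field* is a measurable map with values in $\mathcal A$. We call $G:\mathbb S\to\mathbb R$ *elliptic* if for all $M,N$ there is $A\in\mathcal A$ with $G(M)-G(N)=A:(M-N)$.

Let $\omega=(\omega_z)_{z\in\mathbb Z^2}$ be i.i.d. with values in any measurable space. We assume that $F=F(M,y,\omega)$ is measurable and that, for some $K,\rho_0\ge1$ and $\sigma\in(0,1]$, the following hold for every $\omega$.

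- **(F1)** $F(M,y+z,\omega)=F(M,y,\omega_{\cdot+z})$ for $z\in\mathbb Z^2$, and $F(M,y,\omega)$ depends only on the $\omega_z$ with $|z-y|\le\rho_0$.
- **(F2)** $F$ is $C^3$ in $M$, with $D_MF\in\mathcal A$ and $|F(0,y)|+|D_M^2F|+|D_M^3F|\le K$.
- **(F3)** $|F(M,y)-F(M,y')|+|D_MF(M,y)-D_MF(M,y')|\le K(1+|M|)|y-y'|^\sigma$.

**Remark 2.1.** An example that is in general neither convex nor concave is the entropy-regularized Isaacs operator
$$F(M,y)=-\log\sum_i\Big(\sum_j e^{A_{ij}(y):M+f_{ij}(y)}\Big)^{-1}.$$
The sums are finite, and $A_{ij}\in\mathcal A$ and $f_{ij}$ are uniformly bounded in $C^\sigma$. They may be built locally from Bernoulli variables or from a Poisson point process.

**Remark 2.2.** Every $A\in\mathcal A$ satisfies the Cordes condition. Precisely, $\gamma:=\operatorname{tr}(A)/|A|^2$ lies in $[\lambda/\Lambda^2,\Lambda/\lambda^2]$, and $|\gamma A-I|\le k:=\sqrt{1-\lambda/\Lambda}<1$; see [Spr24, Remarks 2.1 and 2.2].

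The next result is classical in substance; see [Tal65, SS14]. It applies to both (1.1) and (1.2).

**Theorem 2.1 (well-posedness).** *Let $G(M,x)$ be elliptic in $M$ and measurable in $x$, with $G(0,\cdot)\in L^2(\Omega)$. For $f\in L^2(\Omega)$ and $g\in H^2(\Omega)$, there is a unique $v\in H^2(\Omega)$ with $G(D^2v,\cdot)=f$ and $v-g\in H^1_0(\Omega)$. It satisfies*
$$\|v\|_{H^2(\Omega)}\le C\left(\|f-G(0,\cdot)\|_{L^2(\Omega)}+\|g\|_{H^2(\Omega)}\right),\qquad C=C(\lambda,\Lambda,\Omega).$$

## 3. Homogenization

### 3.1. Preliminaries

We write $\|X\|_p:=(\mathbb E|X|^p)^{1/p}$, and $[\![W]\!]_p:=\sup_y\|W(y)\|_p$ for random fields. We fix $R\ge1$. Constants $C$ may depend on $\lambda,\Lambda,K,\sigma,\rho_0,R$ and on the moment exponents involved.

We use four known results. In the first three, $\alpha\in(0,\sigma)$ is a fixed small exponent.

- **(R1)** If $G$ is elliptic, $G(0)=0$, and $v$ is a viscosity solution of $G(D^2v)=0$ in $B_1\subset\mathbb R^2$, then $\|v\|_{C^{2,\alpha}(B_{1/2})}\le C\|v\|_{L^\infty(B_1)}$. See [Nir53] and [FR22, Chapter 4].
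- **(R2)** If $v\in H^2(B_1)$ solves $F(D^2v,y)=c\in\mathbb R$, then $\|v\|_{C^{2,\alpha}(B_{1/2})}\le C(1+|c|+\|v\|_{L^\infty(B_1)})$. This follows from (R1) and [CC95, Theorem 8.1].
- **(R3)** If $A$ is a coefficient field and $v\in H^2(B_1)$ solves $A:D^2v=c\in\mathbb R$, then
$$\|v\|_{C^{1,\alpha}(B_{1/2})}\le C(\|v\|_{L^2(B_1)}+|c|).$$
See [GT01, Theorems 9.20 and 12.4]. If also $1+[A]_{C^\alpha(B_1)}\le\mathcal N$, then Schauder's estimate on a ball of radius $\mathcal N^{-1/\alpha}$ gives
$$|D^2v(0)|\le C\mathcal N^b(\|v\|_{L^2(B_1)}+|c|),\qquad b:=3/\alpha.$$
- **(R4)** Let $X$ be a function of finitely many $\omega_z$. Let $X^z$ be its value when $\omega_z$ is replaced by an independent copy. For $p\ge2$, the Efron–Stein inequality of [BBLM05] states that
$$\|X-\mathbb EX\|_p\le C\Big\|\Big(\sum_z|X^z-X|^2\Big)^{1/2}\Big\|_p.$$

A superscript $z$ will always denote this resampling.

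Let $L$ range over the powers of two with $L\ge16\rho_0$. Constants never depend on $L$. We set $\mathbb T_L:=\mathbb R^2/L\mathbb Z^2$ and $Y:=[0,1)^2$. Unless stated otherwise, integrals and $L^2$-norms are over $\mathbb T_L$, sums in $z$ are over $\mathbb Z^2/L\mathbb Z^2$, and $\operatorname{av}$ is the mean over $\mathbb T_L$. We put
$$d_z(y):=1+\operatorname{dist}(y,z+L\mathbb Z^2),\qquad \mathbf 1_z:=\mathbf 1_{\{d_z\le\rho_0+1\}}.$$

A family of random variables is *tame* if, for every $p<\infty$, its $p$-th moments are bounded uniformly in all parameters, including $L$. Sums and products of tame families are tame. Bounding a supremum by a sum gives
$$\Big\|\sup_{z'}d_z(z')^{-t}|X_{z'}|\Big\|_p\le C\sup_{z'}\|X_{z'}\|_p\qquad\text{if }tp>2.\tag{3.1}$$

### 3.2. Periodic problems

By [Spr24, Theorem 3.1] and scaling, every coefficient field $A$ on $\mathbb T_L$ has a unique invariant measure $r_A\in L^2$. It satisfies $r_A\ge0$, $\operatorname{av}r_A=1$, and $\int r_AA:D^2v=0$ for all $v\in H^2(\mathbb T_L)$.

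**Lemma 3.1 (linear problems).** *Let $A$ be a coefficient field on $\mathbb T_L$ and $h\in L^2$. There is a unique pair of a mean-zero $v\in H^2(\mathbb T_L)$ and $c\in\mathbb R$ such that*
$$A:D^2v-c=h.$$
*Regard $T_Ah:=(D^2v,c)$ as a field with values in $\mathbb S\times\mathbb R$, and let $T_A^*$ be the $L^2$-adjoint of $T_A$. There is $\eta=\eta(\lambda,\Lambda)\in(0,\frac14)$ with the following properties.*

*(i) $\|T_Ah\|_{L^2}\le C\|h\|_{L^2}$ and $\|d_z^\eta T_Ah\|_{L^2}\le C\|d_z^\eta h\|_{L^2}$.*

*(ii) If $A$ and $J$ are random and $0\le\frac12-\frac1q\le\eta$, then $\int\|T_A^*J(y)\|_q^2\,dy\le C\int\|J(y)\|_q^2\,dy$.*

For $J=(J_1,J_0)$, the function $m=T_A^*J$ solves the double-divergence-form problem $D^2:(mA)=D^2:J_1$ with $\int m=-\int J_0$. In particular, $r_A=T_A^*(0,-1)$.

**Corollary 3.1 (random weights).** *Let $p\ge1/\eta$ and $\frac1p=\frac1{p_1}+\frac1{p_2}$. Let $J$ be deterministic. For random coefficient fields $A_1,A_2$, scalar random fields $W,W_2$, and an $\mathbb S\times\mathbb R$-valued random field $W_1$, we have*
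$$\big\|\|W\,T_{A_1}^*J\|_{L^2}\big\|_p\le C[\![W]\!]_p\|J\|_{L^2},$$
$$\big\|\|W_2\,T_{A_2}^*(W_1T_{A_1}^*J)\|_{L^2}\big\|_p\le C[\![W_1]\!]_{p_1}[\![W_2]\!]_{p_2}\|J\|_{L^2}.$$

Let $F_L$ be the operator obtained by extending $(\omega_z)_{z\in[-L/2,L/2)^2}$ periodically. Its law is invariant under integer translations, and $F_L=F$ on $B_{L/4}$.

**Lemma 3.2 (cell problems).** *For each $M\in\mathbb S$, there is a unique pair of a mean-zero $\phi_M=\phi_M^L\in C^{2,\alpha}(\mathbb T_L)$ and a number $\mu_M=\mu_M^L$ such that*
$$F_L(M+D^2\phi_M,y)=\mu_M.$$
*The map $M\mapsto\mu_M$ is elliptic. Set*
$$H_M:=M+D^2\phi_M,\qquad\mathbf H_M:=(H_M,\mu_M),\qquad\zeta_z=\zeta_{z,M}:=\mathbf H_M^z-\mathbf H_M.$$
*For $|M|,|N|\le R$, we have*
$$\|\mathbf H_M\|_{L^2}\le CL,\qquad\|\mathbf H_M-\mathbf H_N\|_{L^2}\le CL|M-N|,\tag{3.2}$$
$$\|d_z^\eta\zeta_z\|_{L^2}\le C\|\mathbf 1_z(1+|H_M|)\|_{L^2}.\tag{3.3}$$

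### 3.3. The effective operator

We begin with a small algebraic rate.

**Lemma 3.3 (construction of $\bar F$).** *As $L\to\infty$, $\mu_M^L$ converges in every $L^p(\mathbb P)$ to a deterministic limit $\bar F(M)$. The function $\bar F$ is elliptic, and*
$$\mathcal E_L:=\sup_{|M|\le R+1}\left(L^{-2}\|\phi_M^L\|_{L^\infty}+|\mu_M^L-\bar F(M)|\right)$$
*satisfies $\|\mathcal E_L\|_p\le CL^{-\eta/4}$ for all $p<\infty$.*

This is enough to control the Hessian on the unit scale.

**Theorem 3.1 (moment bounds).** *For $y\in z+Y$, let $\mathcal N_M(y):=1+\|H_M\|_{C^\alpha(B_4(z))}$. The family $\mathcal N_M(y)$, $|M|\le R$, is tame.*

### 3.4. Corrector estimates

The central estimate bounds the combined influence of all sites.

**Theorem 3.2 (square function estimate).** *Let $|M|\le R$ and $A_M:=D_MF_L(H_M,\cdot)$.*

*(i) For $1/\eta\le p<\bar p$ and arbitrary random variables $Z_z$,*
$$\sup_y\Big\|\Big(\sum_zZ_z^2|\zeta_z(y)|^2\Big)^{1/2}\Big\|_p\le C\sup_z\|Z_z\|_{\bar p}.$$

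*(ii) There is a tame field $\mathcal W_M$ such that, for every realization and every $J\in L^2$,*
$$\sum_z\Big|\int J\cdot\zeta_z\Big|^2\le\|\mathcal W_M\,T_{A_M}^*J\|_{L^2}^2.$$

**Theorem 3.3 (central limit scaling).** *Let $|M|,|N|\le R$ with $M\ne N$. Let $\mathbf X$ be either $\mathbf H_M$ or $(\mathbf H_M-\mathbf H_N)/|M-N|$. For every $p<\infty$ and every deterministic $J\in L^2$,*
$$[\![\mathbf X]\!]_p\le C,\qquad\Big\|\int J\cdot(\mathbf X-\mathbb E\mathbf X)\Big\|_p\le C\|J\|_{L^2}.$$

**Corollary 3.2 (approximation of $\bar F$).** *For $|M|\le R$ and $p<\infty$, we have $\|\mu_M^L-\bar F(M)\|_p\le CL^{-1}$.*

### 3.5. The convergence result

**Theorem 3.4 (convergence rate).** *Assume (F1)–(F3). Let $\Omega\subset\mathbb R^2$ be a bounded convex domain, $f\in L^2(\Omega)$ and $g\in H^2(\Omega)$. Suppose that the solution of (1.2) satisfies $u\in H^3(\Omega)\cap W^{2,\infty}(\Omega)$, and let $\varepsilon\in(0,\frac12]$.*

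*(i) The bound (1.3) holds.*

*(ii) Let $L$ be the smallest admissible period with $\Omega/\varepsilon\subset B_{L/4}$. For $\Omega'\Subset\Omega$,*
$$\mathbb E\int_{\Omega'}\big|D^2u_\varepsilon(x)-H_{D^2u(x)}(\tfrac x\varepsilon)\big|^2\,dx\le C\varepsilon^2|\log\varepsilon|.$$

*Here $C$ also depends on $\Omega$, on the stated norms of $u$, and in (ii) on $\Omega'$.*

Taking $u$ quadratic shows that $\bar F$ is the usual effective operator.

**Remark 3.1.** The hypothesis on $u$ holds if $\partial\Omega$, $f$ and $g$ are smooth. After mollifying $\bar F$, the solution is smooth, and its $C^{2,\alpha}(\overline\Omega)$-norm is bounded uniformly by [Nir53, CC95, SiS14]. If $\tau$ is a smooth vector field tangent to $\partial\Omega$, then $\tau\cdot\nabla(u-g)$ vanishes on $\partial\Omega$ and solves a linear equation with bounded right-hand side. Theorem 2.1 bounds this function in $H^2$. The remaining, purely normal, third derivative is recovered from the differentiated equation.

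**Theorem 3.5 (optimality).** *There is an operator satisfying (F1)–(F3) such that, for $f=g=0$ and all small $\varepsilon$,*
$$\mathbb E\|u_\varepsilon-u\|_{H^1(\Omega)}^2\ge c\,\varepsilon^2|\log\varepsilon|,\qquad\mathbb E\|u_\varepsilon-u\|_{L^2(\Omega)}^2\ge c\,\varepsilon^2,$$
*where $c=c(\Omega)>0$.*

## 4. Collection of the Proofs

We use throughout that $F(M,y)-F(N,y)=A:(M-N)$ with $A=\int_0^1D_MF(tM+(1-t)N,y)\,dt\in\mathcal A$.

### 4.1. Proofs for Section 2

*Proof of Theorem 2.1.* Let $M^\circ$ be the trace-free part of $M$. By ellipticity, the equation $G(M,x)=t$ can be rewritten as
$$\operatorname{tr}M=\Phi(M^\circ,t,x),\qquad\text{where}\quad|\Phi(0,t,x)|\le|t-G(0,x)|/\lambda.$$
If $A\in\mathcal A$ and $A:X=0$, then $|\operatorname{tr}X|\le\sqrt2\,\frac{\Lambda-\lambda}{\Lambda+\lambda}|X^\circ|$. Hence $\sqrt2\,\frac{\Lambda-\lambda}{\Lambda+\lambda}$ is a Lipschitz constant of $\Phi$ in its first argument.

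For $w\in H^2\cap H^1_0(\Omega)$, the Miranda–Talenti inequality $\|D^2w\|_{L^2}\le\|\Delta w\|_{L^2}$ gives $\|(D^2w)^\circ\|_{L^2}\le\|\Delta w\|_{L^2}/\sqrt2$. Therefore
$$\Delta w\mapsto\Phi((D^2w+D^2g)^\circ,f,\cdot)-\Delta g$$
is a contraction of $L^2(\Omega)$. Its fixed point gives $v=w+g$ and the stated bound. ∎

### 4.2. Proofs for Section 3.2

*Proof of Lemma 3.1.* Let $\mathcal R:=D^2\Delta^{-1}$, acting as zero on constants. Consider the norms
$$\|d_z^\beta h\|_{L^2}\quad(0\le\beta\le\tfrac12),\qquad\Big(\int\|h(y)\|_{q'}^2\,dy\Big)^{1/2}\quad(\tfrac43\le q'\le2).$$
The operator $\mathcal R$ has norm $1$ when $\beta=0$ or $q'=2$. It is bounded uniformly in $L$ when $\beta=\frac12$ or $q'=\frac43$. This follows from the weighted and the vector-valued Calderón–Zygmund inequalities, since $d_z$ is an $A_2$-weight with a constant independent of $L$.

By complex interpolation, there is $\eta>0$ such that $k\|\mathcal R\|\le\frac{1+k}2$ whenever $\beta\le\eta$ or $\frac1{q'}-\frac12\le\eta$. In these norms, Remark 2.2 and the Neumann series show that
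$$S:=\big(\mathrm{id}+(\gamma A-I):\mathcal R\big)^{-1}$$
is bounded. So is $\operatorname{av}$, by Hölder's inequality.

By definition of $S$, we have $\gamma A:\mathcal RSh=h-\operatorname{av}(Sh)$. Testing with $r_{\gamma A}$ gives $\operatorname{av}(Sh)=\operatorname{av}(r_{\gamma A}h)$, so $\operatorname{av}(S\gamma)\ge\lambda/\Lambda^2$. A solution is therefore given by
$$c=-\frac{\operatorname{av}(S(\gamma h))}{\operatorname{av}(S\gamma)},\qquad D^2v=\mathcal RS(\gamma h+c\gamma).$$
If $A:D^2v=c$, then testing with $r_A$ gives $c=0$. It follows that $S^{-1}\Delta v=0$, which proves uniqueness.

The formulas show that $T_A$ is bounded in the norms above. This proves (i), and (ii) follows by duality. ∎

*Proof of Corollary 3.1.* Let $\frac1q=\frac12-\frac1p$, so that $\|X\|_p=\sup\{\|ZX\|_2:\|Z\|_q\le1\}$. Such a random variable $Z$ is constant in space, so it commutes with $T_{A_i}^*$. By Hölder's inequality and Lemma 3.1(ii),
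$$\mathbb E\|ZW\,T_{A_1}^*J\|_{L^2}^2\le[\![W]\!]_p^2\int\|T_{A_1}^*(ZJ)(y)\|_q^2\,dy\le C[\![W]\!]_p^2\|J\|_{L^2}^2.$$
For the second bound, apply these two steps twice. Lemma 3.1(ii) is used once with $\frac1q=\frac12-\frac1p$ and once with $\frac1q=\frac12-\frac1{p_2}$. ∎

*Proof of Lemma 3.2.* Define $\Phi$ for $F_L$ as in Section 4.1, and fix $\mu\in\mathbb R$. The same contraction argument, now on mean-zero functions, gives $\phi\in H^2(\mathbb T_L)$ and $t(\mu)\in\mathbb R$ with
$$\Delta\phi+t(\mu)=\Phi(M^\circ+(D^2\phi)^\circ,\mu,y).$$
Equivalently, $F_L(M^\circ+\frac12t(\mu)I+D^2\phi,y)=\mu$.

Subtract two such equations and test with the invariant measure of the resulting coefficient field. This gives
$$\mu-\mu'=\tfrac12\big(t(\mu)-t(\mu')\big)\operatorname{av}(r_A\operatorname{tr}A).$$
Hence $t$ is a bi-Lipschitz bijection of $\mathbb R$, and we can arrange $t(\mu)=\operatorname{tr}M$. Regularity follows from (R2), and uniqueness from Lemma 3.1.

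With a suitable coefficient field $A$ in each line, we have
$$\begin{aligned}
(D^2\phi_M,\mu_M)&=-T_A[F_L(M,\cdot)],\\
(D^2\phi_M-D^2\phi_N,\mu_M-\mu_N)&=-T_A[A:(M-N)],\\
\zeta_z&=T_A[F_L(H_M,\cdot)-F_L^z(H_M,\cdot)].
\end{aligned}$$
The last bracket is bounded by $C\mathbf 1_z(1+|H_M|)$. Lemma 3.1(i) now gives (3.2) and (3.3). The second line also gives $\mu_M-\mu_N=\operatorname{av}(r_AA):(M-N)$, and $\operatorname{av}(r_AA)\in\mathcal A$. ∎

### 4.3. Proofs for Section 3.3

*Proof of Lemma 3.3.* Let $|M|\le R+1$. Since $\|d_z^{-\eta}\|_{L^2}\le CL^{1-\eta}$, the bounds (3.2) and (3.3) give
$$\sum_z(\operatorname{av}|\zeta_z|)^2\le CL^{-2-2\eta}\sum_z\|\mathbf 1_z(1+|H_M|)\|_{L^2}^2\le CL^{-2\eta}.$$
By (R4), $\mu_M$ and each Fourier coefficient $\hat H(n):=\operatorname{av}(H_Me^{-2\pi in\cdot y/L})$, $n\in\mathbb Z^2$, lie within $CL^{-\eta}$ of their expectations in $L^p(\mathbb P)$.

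The function $\mathbb EH_M$ is $\mathbb Z^2$-periodic, so $\mathbb E\hat H(n)=0$ for $0<|n|<L$. Moreover,
$$L^{-2}\|\phi_M\|_{L^\infty}\le C\sum_{n\ne0}|n|^{-2}|\hat H(n)|.$$
The terms with $|n|\ge L$ contribute at most $CL^{-1}$, by Cauchy–Schwarz and (3.2). Hence the left-hand side is at most $CL^{-\eta/2}$ in $L^p(\mathbb P)$.

In $B_{L/4}$, the function $\phi_M^L-\phi_M^{2L}$ solves a linear equation with right-hand side $\mu_M^L-\mu_M^{2L}$. Comparison with a paraboloid gives
$$|\mu_M^L-\mu_M^{2L}|\le CL^{-2}\left(\|\phi_M^L\|_{L^\infty}+\|\phi_M^{2L}\|_{L^\infty}\right).\tag{4.1}$$
Thus $\mu_M^L$ converges in $L^p(\mathbb P)$ at the rate $L^{-\eta/2}$. The limit is deterministic because the variance tends to zero, and it inherits ellipticity.

By (3.2) and Sobolev's inequality, the expression under the supremum in $\mathcal E_L$ is $C$-Lipschitz in $M$. A net of mesh $L^{-\eta/4}$ has at most $CL^{3\eta/4}$ points. For $p\ge3$, we obtain
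$$\|\mathcal E_L\|_p\le CL^{-\eta/4}+CL^{3\eta/(4p)-\eta/2}\le CL^{-\eta/4}.\qquad∎$$

*Proof of Theorem 3.1.* **Step 1: passing to a smaller scale.** We claim that there are $\kappa,C_0>0$ and a power of two $\theta<1$, depending only on $\lambda,\Lambda$, with the following property.

Let $s$ be an admissible period and $e>0$. Let $U\in C^2$ solve $F(D^2U,y)=c$ in $B_{s/4}$, and let $P$ be a quadratic polynomial with $\bar F(D^2P)=c$. Suppose that $|U-P|\le es^2$ in $B_{s/4}$, and that
$$s^{-2}\|\phi_N^s\|_{L^\infty}+|\mu_N^s-\bar F(N)|\le\kappa e\qquad\text{whenever }|N-D^2P|\le e/\kappa.$$
Then there is a quadratic polynomial $P'$ with
$$\bar F(D^2P')=c,\qquad|D^2P'-D^2P|\le C_0e,\qquad|U-P'|\le e(\theta s)^2\ \text{ in }B_{\theta s/4}.$$

Choose $\theta$ and $C_0$ from (R1) as follows. If $G$ is elliptic with $G(0)=0$, and $|V|\le1$ solves $G(D^2V)=0$ in $B_{1/4}$, then the second-order Taylor polynomial $Q$ of $V$ at $0$ satisfies $|D^2Q|\le C_0-1$ and $|V-Q|\le\theta^2/2$ in $B_{\theta/4}$.

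Suppose that the claim fails along a sequence $\kappa_j\to0$. All the data may depend on $j$, although we omit the index from them. Set
$$V_j(x):=\frac{(U-P)(sx)}{es^2},\qquad G_j(N):=\frac{\bar F(D^2P+eN)-c}{e},\qquad\chi_{j,N}(x):=\frac{\phi^s_{D^2P+eN}(sx)}{es^2}.$$
Along a subsequence, $G_j$ converges locally uniformly to an elliptic $G$ with $G(0)=0$. For fixed $N$, we have $\chi_{j,N}\to0$ uniformly, and
$$A_j:D^2\left(V_j-\tfrac12x\cdot Nx-\chi_{j,N}\right)=-G(N)+o(1)\quad\text{in }B_{1/4}.\tag{4.2}$$
Here $A_j$ is a coefficient field and the right-hand side is constant in $x$.

Taking $N=0$ and using (R3), we may assume that $V_j\to V$ locally uniformly. Suppose that $V$ minus a quadratic polynomial with Hessian $N$ has a strict local maximum. Evaluating (4.2) at nearby maximum points gives $G(N)\ge0$. Minima are treated in the same way, so $V$ is a viscosity solution of $G(D^2V)=0$.

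Its Taylor polynomial satisfies $G(D^2Q)=0$. Choose $t_j\to0$ such that $Q_j:=Q+t_j|x|^2$ satisfies $G_j(D^2Q_j)=0$. For large $j$, the polynomial $P':=P+es^2Q_j(\cdot/s)$ has all the required properties. This is a contradiction.

**Step 2: iteration.** By stationarity, it suffices to consider $z=0$. Let $\beta:=\eta/8$ and $\mathcal X:=1+\sum_ss^\beta\mathcal E_s$, where $s$ runs over all admissible periods. By Lemma 3.3, $\mathcal X$ has moments of all orders. Set
$$U:=\tfrac12y\cdot My+\phi_M^L,\qquad e_s:=C_1\mathcal Xs^{-\beta},\qquad s_*:=(C_2\mathcal X)^{1/\beta}.$$
We choose first $C_1\ge1/\kappa$ and then $C_2$ large.

Suppose that $L\ge s_*$. Take $P_L:=\frac12y\cdot(M+tI)y$, where $\bar F(M+tI)=\mu_M^L$. Then $|t|\le C\mathcal E_L$. Hence $|D^2P_L-M|\le e_L$, and $|U-P_L|\le e_LL^2$ in $B_{L/4}$.

Apply Step 1 with $e=e_s$ at the scales $s=L,\theta L,\theta^2L,\dots$, as long as $s\ge s_*$. The numbers $e_s$ grow geometrically along this sequence and stay below $C_1/C_2$. Thus $|D^2P_s-M|\le Ce_s$, and all matrices $N$ occurring in Step 1 satisfy $|N|\le R+1$. The smallness hypothesis holds because $\mathcal E_s\le\kappa e_s$.

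The iteration ends at a scale $s\in[\theta s_*,s_*)$. It shows that $U$ is within $Cs_*^2$ of an affine function on $B_6$. If $L<s_*$, the same conclusion follows directly from (3.2). In both cases, (R2) gives $\mathcal N_M(0)\le Cs_*^2$. ∎

### 4.4. Proofs for Section 3.4

For a pair $\zeta=(D^2v,c)$ and $1\le s\le L/2$, define the seminorm
$$|\zeta|_{y,s}:=s^{-3}\inf_{l\text{ affine}}\|v-l\|_{L^2(B_s(y))}+|c|.$$
The embedding $H^2(B_1)\subset L^2(B_1)$ is Hilbert–Schmidt in dimension two. By scaling, there are deterministic fields $J_i$, supported in $B_s(y)$, such that
$$|\zeta|_{y,s}^2\le\sum_i\Big|\int J_i\cdot\zeta\Big|^2,\qquad\sum_i\|J_i\|_{L^2}^2\le Cs^{-2}.\tag{4.3}$$

*Proof of Theorem 3.2.* We omit the index $M$ and assume $\sup_z\|Z_z\|_{\bar p}\le1$.

**Step 1: the remainder.** Taylor's formula gives $\zeta_z=T_Ah_z$, where
$$h_z:=A:(H^z-H)-F_L^z(H^z,\cdot)+F_L(H,\cdot),\qquad|h_z|\le C|\zeta_z|^2+C\mathbf 1_z(1+|H^z|).$$
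The coefficient field $A=A_M$ does not depend on $z$.

The family $\mathcal N_z(y):=\mathcal N(y)+\mathcal N^z(y)$ is tame, because resampling preserves the law. It satisfies
$$|\zeta_z|\le C\mathcal N_z,\qquad|h_z|\le C\mathcal N_z^2.$$
If $d_z(y)>\rho_0+3$, then $F_L^z=F_L$ in $B_1(y)$. There, $\phi^z-\phi$ solves a linear equation with right-hand side $\mu^z-\mu$, and the coefficient field has $C^\alpha$-seminorm at most $C\mathcal N_z(y)$. By (R3),
$$|\zeta_z(y)|\le C\mathcal N_z(y)^b|\zeta_z|_{y,1}\qquad\text{if }d_z(y)>\rho_0+3.\tag{4.4}$$

By (3.1), (3.3) and Theorem 3.1, the family
$$\mathcal K_z:=\int d_z^\eta\mathcal N_z^{2b}|\zeta_z|^2\le\|d_z^\eta\zeta_z\|_{L^2}^2\,\sup\left(d_z^{-\eta}\mathcal N_z^{2b}\right)$$
is tame. For $\delta\in(0,1]$, set $\rho_z:=\rho_0+3+(\mathcal K_z/\delta^2)^{1/\eta}$. Then
$$\int_{\{d_z>\rho_z\}}\mathcal N_z^{2b}|\zeta_z|^2\le\delta^2.\tag{4.5}$$

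**Step 2: a pathwise bound.** Let $J\in L^2$ and $m:=T_A^*J$, so that $\int J\cdot\zeta_z=\int mh_z$. On $\{d_z>\rho_z\}$, (4.4) gives
$$|h_z(y)|\le C\mathcal N_z(y)^b|\zeta_z(y)|\,|\zeta_z|_{y,1}.$$
On the complement, we use $|h_z|\le C\mathcal N_z^2$. By Cauchy–Schwarz and (4.5),
$$\Big|\int J\cdot\zeta_z\Big|^2\le C\delta^2\int m(y)^2|\zeta_z|_{y,1}^2\,dy+C\rho_z^2\int_{\{d_z\le\rho_z\}}m^2\mathcal N_z^4.$$
Since $\mathbf 1_{\{d_z\le\rho_z\}}\le\rho_z^4d_z^{-4}$, summation over $z$ yields
$$\sum_zZ_z^2\Big|\int J\cdot\zeta_z\Big|^2\le C\int m^2\left(\delta^2\mathcal S^2+\mathcal V^2\right),\tag{4.6}$$
where $C$ is independent of $\delta$ and
$$\mathcal S(y)^2:=\sum_zZ_z^2|\zeta_z|_{y,1}^2,\qquad\mathcal V(y)^2:=\sum_zZ_z^2\rho_z^6\mathcal N_z(y)^4d_z(y)^{-4}.$$
Since $p<\bar p$, the inequalities of Minkowski and Hölder give $[\![\mathcal V]\!]_p\le C_\delta$.

**Step 3: absorption.** For fixed $L$, (3.2) shows that $[\![\mathcal S]\!]_p$ is finite. Apply (4.6) to the fields $J_i$ from (4.3) with $s=1$, and sum over $i$. Minkowski's inequality in $L^{p/2}(\mathbb P)$ and Corollary 3.1 give
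$$[\![\mathcal S]\!]_p^2\le C\delta^2[\![\mathcal S]\!]_p^2+C_\delta.$$
Choosing $\delta$ small, we obtain $[\![\mathcal S]\!]_p\le C$.

To prove (i), fix $y$ and apply this bound to the weights $Z_z\mathcal N_z(y)^b$. They are bounded in $L^{p'}(\mathbb P)$ for $p<p'<\bar p$. By (4.4), this controls all sites with $d_z(y)>\rho_0+3$. The remaining sites are bounded in number, and for them we use $|\zeta_z|\le C\mathcal N_z$.

To prove (ii), take $Z_z=1$ and $\delta=1$ in (4.6), and set $\mathcal W^2:=C(\mathcal S^2+\mathcal V^2)$. This field is tame, because the bounds on $\mathcal S$ and $\mathcal V$ then hold for all large $p$. ∎

*Proof of Theorem 3.3.* It suffices to treat $p>2/\eta$. For $\mathbf X=\mathbf H_M$, combine Theorem 3.1, Theorem 3.2(ii), Corollary 3.1 and (R4).

Now let $\mathbf X=(\Gamma,\nu):=(\mathbf H_M-\mathbf H_N)/|M-N|$. Then $\Gamma$ is a Hessian, and
$$\tilde A:\Gamma=\nu,\qquad\tilde A:=\int_0^1D_MF_L(tH_M+(1-t)H_N,\cdot)\,dt.$$
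Choose exponents $p<p_1<\bar p<p/(1-\alpha)$, and put
$$\mathfrak n:=1+\big\|\|\Gamma\|_{L^\infty(Y)}\big\|_{\bar p}.$$
This number is finite for each $L$, by (3.2), (R2) and (R3). By stationarity, $Y$ may be replaced by any $z+Y$.

**Step 1: fluctuations in terms of $\mathfrak n$.** Let $a_z:=\mathbf 1_z+|\zeta_{z,M}|+|\zeta_{z,N}|$. By (F2),
$$|\tilde A^z-\tilde A|\le Ca_z,\qquad\tilde A^z-\tilde A=\mathcal B_M(H_M^z-H_M)+\mathcal B_N(H_N^z-H_N)+O(a_z^2).$$
Here $\mathcal B_M,\mathcal B_N$ are bounded fields of linear maps on $\mathbb S$ that do not depend on $z$. Subtracting the equations for $\Gamma^z$ and $\Gamma$ in two ways gives
$$\mathbf X^z-\mathbf X=-T_{\tilde A^z}\big[(\tilde A^z-\tilde A):\Gamma\big]=-T_{\tilde A}\big[(\tilde A^z-\tilde A):\Gamma^z\big].\tag{4.7}$$

Set $Z_z:=\|a_z\Gamma\|_{L^2}$. The first identity gives $\|\Gamma^z-\Gamma\|_{L^2}\le CZ_z$. Also,
$$Z_z\le\|d_z^\eta a_z\|_{L^2}\,\sup\left(d_z^{-\eta}|\Gamma|\right).$$
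The first factor is tame by (3.3) and Theorem 3.1. Hence (3.1) gives $\|Z_z\|_{p_1}\le C\mathfrak n$.

Let $m:=T_{\tilde A}^*J$, $J_M:=-m\,(\mathcal B_M^*\Gamma,0)$ and $J_N:=-m\,(\mathcal B_N^*\Gamma,0)$. Write $\Gamma^z=\Gamma+(\Gamma^z-\Gamma)$ in the second identity of (4.7). We obtain
$$\begin{aligned}
\Big|\int J\cdot(\mathbf X^z-\mathbf X)-\int J_M\cdot\zeta_{z,M}-\int J_N\cdot\zeta_{z,N}\Big|
&\le C\int|m|a_z\left(a_z|\Gamma|+|\Gamma^z-\Gamma|\right)\\
&\le CZ_z\|ma_z\|_{L^2}.
\end{aligned}$$
Theorem 3.2(ii) holds pathwise, so it applies to the random fields $J_M$ and $J_N$. Therefore
$$\sum_z\Big|\int J\cdot(\mathbf X^z-\mathbf X)\Big|^2\le C\|\mathcal W_MT_{A_M}^*J_M\|_{L^2}^2+C\|\mathcal W_NT_{A_N}^*J_N\|_{L^2}^2+C\int m^2\sum_zZ_z^2a_z^2.$$
For the first two terms, use the second bound of Corollary 3.1. For the last term, use its first bound and Theorem 3.2(i). With (R4), this gives
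$$\Big\|\int J\cdot(\mathbf X-\mathbb E\mathbf X)\Big\|_p\le C\mathfrak n\|J\|_{L^2}.\tag{4.8}$$

**Step 2: the bound on $\mathfrak n$.** Let $8\le s\le L/2$. Apply the first estimate of (R3), rescaled to $B_s$, and then the second on the balls $B_1(y)$ with $y\in Y$. This gives
$$X_0:=(\mathcal N_M(0)+\mathcal N_N(0))^{-b}\|\Gamma\|_{L^\infty(Y)}\le Cs^{1-\alpha}|\mathbf X|_{0,s}.$$
By (3.2), (4.3) and the $\mathbb Z^2$-periodicity of $\mathbb E\mathbf X$, we have $|\mathbb E\mathbf X|_{0,s}\le C$ and $|\mathbf X|_{0,L/2}\le C$. By (4.3) and (4.8),
$$\big\||\mathbf X-\mathbb E\mathbf X|_{0,s}\big\|_p\le C\mathfrak n/s.$$
Markov's inequality yields
$$\mathbb P\left(X_0>Cs^{1-\alpha}\right)\le(C\mathfrak n/s)^p\qquad\text{for all }s\ge8,$$
the probability being zero when $s>L/2$.

It follows that $\|X_0\|_{p'}\le C\mathfrak n^{1-\alpha}$ for every $p'<p/(1-\alpha)$. Take $p'>\bar p$. Hölder's inequality and Theorem 3.1 give $\mathfrak n\le1+C\mathfrak n^{1-\alpha}$, so $\mathfrak n\le C$. Together with (4.8), this proves the theorem. ∎

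*Proof of Corollary 3.2.* We use a Littlewood–Paley decomposition. Let $\chi$ be smooth and radial, equal to $1$ on $B_{1/2}$ and to $0$ outside $B_1$. Define Fourier multipliers on $\mathbb T_L$ by
$$\Pi_1:=1-\chi(\xi),\qquad\Pi_s:=\chi(s\xi/2)-\chi(s\xi)\quad(s=2,4,\dots,L).$$
Their sum is the identity on mean-zero functions. We claim that, for $j=0,1,2$ and $|M|,|N|\le R$,
$$[\![D^j\Pi_s\phi_M]\!]_p\le Cs^{1-j},\qquad[\![D^j\Pi_s(\phi_M-\phi_N)]\!]_p\le Cs^{1-j}|M-N|.\tag{4.9}$$

For $s\ge2$, the multiplier is supported in $\frac1{2s}\le|\xi|\le\frac2s$. Since $\mathbb E\phi_M$ is $\mathbb Z^2$-periodic, $\mathbb E\Pi_s\phi_M=0$. By Plancherel's identity, each component of $D^j\Pi_s\phi_M(y)$ is the integral of $D^2\phi_M$ against a deterministic field of $L^2$-norm at most $Cs^{1-j}$. The second bound of Theorem 3.3 then gives (4.9). For $s=1$, $D^j\Pi_1\phi_M$ is the convolution of $D^2\phi_M$ with a measure of bounded total variation, and the first bound of Theorem 3.3 applies.

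For $p>2$, Morrey's inequality on the scale $s$ and (4.9) give
$$\big\|\|\Pi_s\phi_M\|_{L^\infty}\big\|_p\le Cs(L/s)^{2/p}.$$
Summing over $s$, we find $\big\|\|\phi_M\|_{L^\infty}\big\|_p\le CL$. It remains to sum (4.1) over the periods $L,2L,4L,\dots$. ∎

### 4.5. Proofs for Section 3.5

*Proof of Theorem 3.4.* Take $L$ as in (ii), so that $L$ is comparable to $1/\varepsilon$. Let $R:=1+\|D^2u\|_{L^\infty(\Omega)}$. Extend $D^2u$ to a field $M\in H^1(\mathbb R^2;\mathbb S)$ with $|M|\le R$.

**Step 1: the expansion.** Let $\varrho\in C_c^\infty(B_{1/2})$ be nonnegative with integral one, and let $\varrho_t:=t^{-2}\varrho(\cdot/t)$. We mollify the slow variable on the scale of each dyadic piece of the corrector:
$$w:=\sum_sw_s,\qquad w_s(x):=\varepsilon^2\int_{\mathbb R^2}\varrho_{\varepsilon s}(x-x')\,(\Pi_s\phi_{M(x')})(\tfrac x\varepsilon)\,dx'.$$
Then $w\in C^2$, and (4.9) gives
$$[\![w_s]\!]_p\le C\varepsilon^2s,\qquad[\![\nabla w_s]\!]_p\le C\varepsilon.\tag{4.10}$$

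Define
$$Q_s(x):=D^2w_s(x)-(D^2\Pi_s\phi_{M(x)})(\tfrac x\varepsilon),\qquad Q:=\sum_sQ_s.$$
The mollifier has integral one and its derivatives have integral zero. Hence $Q_s(x)$ is obtained from the formula for $D^2w_s(x)$ by replacing $\phi_{M(x')}$ with $\phi_{M(x')}-\phi_{M(x)}$. By (4.9),
$$\|Q_s(x)\|_2\le\frac{C}{s\,|B_{\varepsilon s}|}\int_{B_{\varepsilon s}(x)}|M(x')-M(x)|\,dx'.$$
Since $M\in H^1$, it follows that $\mathbb E\|Q_s\|_{L^2(\Omega)}^2\le C\varepsilon^2$.

By stationarity, the Fourier coefficients of two correctors satisfy
$$\mathbb E\big[\hat\phi_N(\xi)\overline{\hat\phi_{N'}(\xi')}\big]=0\qquad\text{unless }\xi-\xi'\in2\pi\mathbb Z^2.$$
For fixed $x$ and $s\ge2$, both $Q_s(x)$ and $\nabla w_s(x)$ are deterministic linear combinations of such coefficients with $\frac1{2s}\le|\xi|\le\frac2s$. The terms with indices $s\ge2$ and $s'\ge8s$ are therefore orthogonal in $L^2(\mathbb P)$. There are at most $C|\log\varepsilon|$ scales, so
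$$\mathbb E\left[\|Q\|_{L^2(\Omega)}^2+\|\nabla w\|_{L^2(\Omega)}^2\right]\le C\varepsilon^2|\log\varepsilon|.\tag{4.11}$$

For $0<t\le C$, Morrey's inequality has the scaled form
$$\|v\|_{C^{3/4}(\overline\Omega)}\le Ct^{-7/8}\left(\|v\|_{L^{16}(\Omega)}+t\|\nabla v\|_{L^{16}(\Omega)}\right).$$
Taking $v=w_s$ and $t=\varepsilon s$, and using (4.10), we obtain
$$\big\|\|w\|_{C^{3/4}(\overline\Omega)}\big\|_2\le C\varepsilon\sum_s(\varepsilon s)^{1/8}\le C\varepsilon.\tag{4.12}$$

**Step 2: the error equation.** In $\Omega$, we have
$$D^2(u+w)(x)=H_{M(x)}(\tfrac x\varepsilon)+Q(x),\qquad\bar F(M(x))=f(x).$$
Also, $F_L=F$ on $\Omega/\varepsilon$. Hence $e:=u+w-u_\varepsilon\in H^2(\Omega)$ solves
$$A:D^2e=h\quad\text{in }\Omega,\qquad e=w\quad\text{on }\partial\Omega,$$
where $A$ is a coefficient field and
$$|h(x)|\le C|Q(x)|+|\mu^L_{M(x)}-\bar F(M(x))|.$$
Corollary 3.2 and (4.11) give $\mathbb E\|h\|_{L^2(\Omega)}^2\le C\varepsilon^2|\log\varepsilon|$.

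By Theorem 2.1, we can write $e=e_1+e_2$ with
$$e_1\in H^2\cap H^1_0(\Omega),\qquad\|e_1\|_{H^2(\Omega)}\le C\|h\|_{L^2(\Omega)},\qquad A:D^2e_2=0.$$

**Step 3: the boundary layer.** Let $x_0\in\partial\Omega$, and let $\mathbf n$ be the inner unit normal of a supporting line at $x_0$. The function
$$|x-x_0|^{3/4}+\frac{4\Lambda}{\lambda}\big((x-x_0)\cdot\mathbf n\big)^{3/4}$$
is a supersolution in $\Omega$ for every coefficient field. Aleksandrov's maximum principle [GT01, Theorem 9.1] therefore gives
$$|e_2(x)-w(x_0)|\le C\|w\|_{C^{3/4}(\overline\Omega)}|x-x_0|^{3/4}.$$
By (R3), rescaled to interior balls,
$$|\nabla e_2(x)|\le C\|w\|_{C^{3/4}(\overline\Omega)}\operatorname{dist}(x,\partial\Omega)^{-1/4}.$$
The right-hand side is square integrable, so
$$\|e_2\|_{H^1(\Omega)}+\|e_2\|_{L^\infty(\Omega)}\le C\|w\|_{C^{3/4}(\overline\Omega)}.$$

Since $u_\varepsilon-u=w-e_1-e_2$ and $H^2(\Omega)\subset L^\infty(\Omega)$, part (i) follows from (4.11) and (4.12).

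For (ii), apply Theorem 2.1 to the product of $e_2$ with a cutoff function. This gives $\|e_2\|_{H^2(\Omega')}\le C\|e_2\|_{H^1(\Omega)}$. The claim follows from the identity $D^2u_\varepsilon(x)-H_{M(x)}(\frac x\varepsilon)=Q(x)-D^2e(x)$. ∎

*Proof of Theorem 3.5.* Let $\omega_z=\pm1$ with equal probabilities. With $\varrho$ as above, set
$$F(M,y):=\operatorname{tr}M-\sum_{z\in\mathbb Z^2}\omega_z\varrho(y-z).$$
Then $\bar F(M)=\operatorname{tr}M$ and $u=0$. Moreover, $u_\varepsilon=\sum_z\omega_zv_z$, where $v_z\in H^1_0(\Omega)$ solves $\Delta v_z=\varrho(\frac\cdot\varepsilon-z)$. By independence,
$$\mathbb E\|\nabla u_\varepsilon\|_{L^2(\Omega)}^2=\sum_z\|\nabla v_z\|_{L^2(\Omega)}^2,\qquad\mathbb E\|u_\varepsilon\|_{L^2(\Omega)}^2=\sum_z\|v_z\|_{L^2(\Omega)}^2.$$

Fix a ball $B_{3d}(x_1)\subset\Omega$. For small $\varepsilon$, at least $c\varepsilon^{-2}$ sites satisfy $\varepsilon z\in B_d(x_1)$. For each of them, test the equation for $v_z$ with
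$$\min\left\{\log^+\frac{d}{|x-\varepsilon z|},\ \log\frac d\varepsilon\right\}.$$
This gives $\|\nabla v_z\|_{L^2(\Omega)}^2\ge\frac{\varepsilon^4}{2\pi}\log\frac d\varepsilon$. Testing instead with a fixed function in $C_c^\infty(\Omega)$ that equals $1$ on $B_{2d}(x_1)$ gives $\|v_z\|_{L^2(\Omega)}\ge c\varepsilon^2$. Summing over these sites proves both bounds. ∎
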